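\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Almost Algebraic Cusp Forms beyond Chenevier's Critical Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chenevier's automorphic Hermite--Minkowski theorem gives finitely many algebraic cusp forms
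on the groups $\GL_m$ over $\Q$, with $m$ varying, of given conductor and motivic weight at
most $23$. His proof tolerates small perturbations of the weights. We show that in this
stable form the theorem is false in every large motivic weight. For each large $w$ there
are level one cuspidal representations of unbounded dimension whose weights all lie within
$O(1/\log w)$ of $\{0,w\}$. The proof rests on a difference equation for Whittaker
functions of representations induced from discrete series. It produces a wave packet with
almost algebraic spectrum that sits deep in the cusp, where forming Poincar\'e series
preserves norms. Arthur's multipliers then transfer the spectral localization to the
automorphic spectrum. The case of exactly algebraic weights remains open.
\end{abstract}

\section{Introduction}

Only finitely many algebraic cuspidal automorphic representations of the groups $\GL_m$
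over $\Q$, with $m$ varying, have a given conductor and weights in $\{0,\dots,23\}$. This is
Chenevier's generalization of the Hermite--Minkowski theorem \cite[Theorem A]{Chenevier}.
Under GRH it extends to weight $24$. The proof applies the explicit formula to
$L(s,\pi\times\pi^\vee)$, and it succeeds in weight $w$ when a critical scale $r(w)$ exceeds
one. Xu \cite{Xu} proved that $r(w)$ decreases strictly and is asymptotic to $8\pi/w$. He
also showed that past the critical scale a single positive integral vector makes all of the
relevant quadratic forms negative. The explicit formula therefore leaves room for infinite
families in large weight, and Chenevier asks whether his theorem survives in weight $25$
and beyond \cite[Section 1.3]{Chenevier}.

We prove that infinite families exist once the weights may move slightly. For an integer
$a\geq1$, let $D_a$ be the discrete series representation of $\GL_2(\R)$ attached to modular
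forms of weight $a+1$. Put $D_a[\lambda]=D_a\otimes|\det|^\lambda$. The weights of
$D_a[\lambda]$, that is, the entries of its infinitesimal character, are $\lambda\pm a/2$.
The symbol $\times$ denotes normalized parabolic induction.

\begin{theorem}[Almost algebraic cusp forms]\label{thm:main}
There are absolute constants $C$ and $w_0$ with the following property. For every integer
$w\geq w_0$ there are cuspidal automorphic representations $\pi$ of $\GL_m$ over $\Q$, with
$m$ even and arbitrarily large, which are unramified at every prime, have trivial central
character, and satisfy
\begin{equation}\label{eq:main}
 \pi_\infty\simeq D_w[\lambda_1]\times\dots\times D_w[\lambda_{m/2}],\qquad
 \max_j|\lambda_j|\leq\frac C{\log w}.
\end{equation}
\end{theorem}

Every weight of $\pi\otimes|\det|^{w/2}$ is thus within $C/\log w$ of $0$ or of $w$,
however large the dimension is. For number fields, class field towers show that the root
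discriminant can stay bounded as the degree grows \cite{GS}. Theorem~\ref{thm:main} is the
corresponding statement for cusp forms. It holds over $\Q$ in level one, although $\Q$ has no
unramified extension.

To compare it with Chenevier's theorem, let $I_a$ be the Langlands parameter of $D_a$.
Let $\mathcal V_w$ consist of the $I_a$ with $1\leq a\leq w$ and $a\equiv w\pmod 2$, together
with $1$ and $\mathrm{sgn}$ if $w$ is even. Consider cuspidal $\pi$ whose central character
is trivial on $\R_{>0}$. We call $\pi$ \emph{$\varepsilon$-algebraic of weight $w$} if the
parameter of $\pi_\infty$ is
\begin{equation}\label{eq:almost}
 \bigoplus_j V_j\otimes|\cdot|^{\lambda_j},\qquad V_j\in\mathcal V_w,\quad
 |\lambda_j|\leq\varepsilon .
\end{equation}
For $\varepsilon=0$ this says that $\pi\otimes|\det|^{w/2}$ is algebraic with weights in
$\{0,\dots,w\}$.

\begin{theorem}[Finiteness and its failure]\label{thm:transition}
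There is $\varepsilon_0>0$ such that the following holds for
$0<\varepsilon\leq\varepsilon_0$, with the dimension allowed to vary.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $w\leq23$, there are finitely many $\varepsilon$-algebraic representations of weight
$w$ and of any given conductor.
\item If $w\geq e^{C/\varepsilon}$, there are infinitely many $\varepsilon$-algebraic
representations of weight $w$ and conductor one.
\end{enumerate}
\end{theorem}

Part (i) is Chenevier's argument, and part (ii) is the new assertion. Together they show
that the stable finiteness theorem has a finite critical weight, whatever test functions or
hypotheses on zeros are used. We do not show that the $\lambda_j$ in \eqref{eq:main} can be
made zero, so Chenevier's question itself is not settled here. A positive answer in all
weights would have to separate algebraic parameters from parameters at distance
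$O(1/\log w)$ from them.

The proof works on $\GL_{2n}$ with $w$ fixed and $n\to\infty$. We form a wave packet from the
Whittaker functions of $D_w[\ii t_1]\times\dots\times D_w[\ii t_n]$ with all $t_j$ small. A
difference equation gives an exact formula for the mean square length of the last row of the
matrix variable. It shows that the packet lies at depth about $n\log w$ in the cusp. The
Poincar\'e series of a function supported there has no Kloosterman terms. The available
margin is large enough to apply spectral multipliers that exclude even one misplaced weight.
This gives an isobaric representation with the required weights and with small Hecke
eigenvalues. Such representations cannot be assembled from a finite supply of cusp forms.

The algebraic level one forms of motivic weight at most $22$ were classified by Chenevier
and Lannes \cite{CL}; see also \cite{CT}. In fixed dimension, cusp forms exist by the Weyl
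law \cite{Muller,LV}, but that law concerns weights tending to infinity. The level one forms of
Boxer, Calegari and Gee \cite{BCG} are regular, so their weights grow with the dimension. We
know of no construction in the literature of level one cusp forms of unbounded dimension with
bounded weights. The difference equation below is an analogue, for a nontrivial $K$-type, of
the dual Toda equation for spherical Whittaker functions \cite{Babelon,vDE}. The Bruhat
analysis of Poincar\'e series is classical \cite{Stevens}, and the vanishing of Kloosterman
terms for reasons of support is also central in \cite{Blomer}.

Section~\ref{sec:whittaker} proves the difference equation, and Section~\ref{sec:packets}
locates the wave packet. Section~\ref{sec:poincare} passes to the automorphic spectrum.
Section~\ref{sec:cuspidal} extracts cusp forms and proves both theorems.
Appendix~\ref{app:multiplier} constructs the multiplier. Throughout, $k=2n$,
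$G=\GL_k(\R)$, $K=\mathrm O(k)$, and $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$. We write $N$ for the
upper unitriangular group and $\psi(u)=\exp(2\pi\ii\sum u_{j,j+1})$. For
$g=u\exp(x)\kappa$, with $u\in N$, $x\in\R^k$ diagonal and $\kappa\in K$, we put
$y_j=e^{x_j-x_{j+1}}$. The modulus characters of the Borel subgroup and of the standard
parabolic subgroup of type $(2,\dots,2)$ are $\Delta_B$ and $\Delta_P$.

\section{Whittaker functions and a difference equation}\label{sec:whittaker}

Let $w\geq3$ and $n\geq3$. For a unitary representation $(\tau,V)$ of $K$, we consider
functions $W:G\to V$ with $W(ug\kappa)=\psi(u)\tau(\kappa)^{-1}W(g)$, and we set
\[
 \|W\|^2=\int_{\R^k}|W(\exp x)|^2\Delta_B(\exp x)^{-1}\dd x .
\]
Two families of representations will occur:
\[
 I(\lambda)=D_w[\lambda_1]\times\dots\times D_w[\lambda_n],\qquad
 I^\flat(\lambda)=D_{w-1}[\lambda_1]\times D_w[\lambda_2]\times\dots\times D_w[\lambda_n].
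\]
Let $\tau$ and $\tau^\flat$ be the irreducible representations of $K$ whose restrictions to
$\mathrm{SO}(k)$ have highest weights
\[
 (w+1,\dots,w+1,\pm(w+1))\qquad\text{and}\qquad(w+1,\dots,w+1,\pm w).
\]
The $\mathrm{SO}(2)$-weights of $D_a$ are $\pm(a+1),\pm(a+3),\dots$. By Frobenius reciprocity,
$\tau$ and $\tau^\flat$ are the lowest $K$-types of the two families, and each has
multiplicity one.

The Rankin--Selberg factors of the pairs $(D_w,D_w)$ and $(D_{w-1},D_w)$ are
\[
 L(s)=\Gamma_\C(s)\Gamma_\C(s+w),\qquad
 L^\flat(s)=\Gamma_\C(s+\tfrac12)\Gamma_\C(s+w-\tfrac12).
\]
Put
\[
 c(\lambda)=\prod_{j<l}L(\lambda_j-\lambda_l),\qquad
 c^\flat(\lambda)=\prod_{l>1}L^\flat(\lambda_1-\lambda_l)\prod_{1<j<l}L(\lambda_j-\lambda_l),
\]
and let $\mu(\lambda)=1/(c(\lambda)c(-\lambda))$ and
$\mu^\flat(\lambda)=1/(c^\flat(\lambda)c^\flat(-\lambda))$. The lowest Whittaker function of
$D_a$, of norm one for $\dd y/y^2$, is
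\[
 \varphi_a(y)=\Bigl(\frac{(4\pi)^a}{\Gamma(a)}\Bigr)^{1/2}y^{(a+1)/2}e^{-2\pi y}.
\]
It satisfies
\begin{equation}\label{eq:lower}
 y^{-1/2}\varphi_w(y)=\Bigl(\frac{4\pi}{w-1}\Bigr)^{1/2}\varphi_{w-1}(y).
\end{equation}
Finally, for $T\in\R$ and $\xi_j>0$, write
\[
 \begin{gathered}
 z_T=\diag(e^T1_2,e^{2T}1_2,\dots,e^{nT}1_2),\qquad
 a_\xi=\diag(\xi_1^{1/2},\xi_1^{-1/2},\dots,\xi_n^{1/2},\xi_n^{-1/2}),\\
 E(\lambda,T)=\Delta_P(z_T)^{1/2}\exp\Bigl(2T\sum_j(n+1-j)\lambda_j\Bigr).
 \end{gathered}
\]

The next proposition collects known facts in the normalization that we need.

\begin{proposition}\label{prop:standard}
There are functions $W_\lambda$ and $W^\flat_\lambda$ of types $\tau$ and $\tau^\flat$,
meromorphic in $\lambda\in\C^n$, whose coordinates are Whittaker functions of $I(\lambda)$ and
$I^\flat(\lambda)$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
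\item Both are holomorphic where all $|\re(\lambda_j-\lambda_l)|<1$. For fixed $g$ they have at
most polynomial growth in closed vertical strips there. The function $W_\lambda$ is symmetric
in $\lambda_1,\dots,\lambda_n$, and $W^\flat_\lambda$ is symmetric in
$\lambda_2,\dots,\lambda_n$.
\item There are unit vectors $e$ and $e^\flat$ such that, if all
$\re(\lambda_j-\lambda_{j+1})$ are large and $T\to+\infty$,
\[
 \frac{W_\lambda(z_Ta_\xi)}{E(\lambda,T)}\to c(\lambda)\prod_{j\leq n}\varphi_w(\xi_j)\,e,\qquad
 \frac{W^\flat_\lambda(z_Ta_\xi)}{E(\lambda,T)}\to
 c^\flat(\lambda)\,\varphi_{w-1}(\xi_n)\prod_{j<n}\varphi_w(\xi_j)\,e^\flat .
\]
\item Let $A$ be a smooth function on $\R^n$ with Gaussian decay, having the symmetry of the
relevant family in \textup{(i)}. With a constant $c_k$ depending only on $k$,
\begin{align*}
 \Bigl\|\int A(t)W_{\ii t}\,\mu(\ii t)\dd t\Bigr\|^2&=c_k\,n!\int|A(t)|^2\mu(\ii t)\dd t,\\
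 \Bigl\|\int A(t)W^\flat_{\ii t}\,\mu^\flat(\ii t)\dd t\Bigr\|^2
 &=c_k\,(n-1)!\int|A(t)|^2\mu^\flat(\ii t)\dd t .
\end{align*}
The integrands on the right are the spectral measures of these wave packets in
$L^2(N\backslash G,\psi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat $I(\lambda)$; the other family is handled in the same way. Realize each discrete
series unitarily in its Whittaker model, with the $L^2$ norm modulo the centre. Let
$J_\lambda$ be the Jacquet integral of the lowest $K$-type, taken in the compact picture. It
converges far in the positive chamber and extends to an entire function with polynomial growth
in vertical strips. It comes from a nonzero Whittaker functional, which is unique up to a
scalar \cite[Chapter 15]{Wallach}, \cite{vdB}.

Let $M(s)$ be the standard intertwining operator exchanging two adjacent factors whose
exponents differ by $s$. The operator $L(1+s)L(s)^{-1}M(s)$ is unitary for imaginary $s$ and
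is rational in $s$ on each $K$-type. Its product with the corresponding operator at $-s$ is a
constant of modulus one \cite{Shahidi85}, \cite[Theorem 2.1]{Arthur89}. For $\re s>0$ it is
holomorphic, and it does not kill the lowest $K$-type, which survives in the Langlands quotient
\cite{Vogan}. On that $K$-type it is therefore a rational function without zeros or poles,
hence a constant of modulus one.

Take $W_\lambda$ to be a constant multiple of
$\prod_{j<l}L(1+\lambda_j-\lambda_l)J_\lambda$. The local coefficient of $M(s)$ is a constant
times $L(1-s)/L(s)$ \cite{Shahidi85}. Hence an adjacent transposition multiplies $W_\lambda$ by
a constant. Evaluation at an imaginary $\lambda$ with $s=0$, where $W_\lambda\ne0$, shows that
this constant is one. This gives (i).

For (ii), conjugate the variable of integration in $J_\lambda(z_Ta_\xi)$ by $z_T$. The additive
character tends to one. By dominated convergence, the limit is the long intertwining operator
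followed by the Whittaker functional of the Levi subgroup. On the lowest $K$-type that operator
is a constant times $\prod_{j<l}L(\lambda_j-\lambda_l)/L(1+\lambda_j-\lambda_l)$, which gives
(ii) once the constant multiple is fixed.

Part (iii) is the Whittaker--Plancherel theorem for these two components
\cite[Chapter 15]{Wallach}, \cite[Section 2.14]{BP}. The density for the Jacquet integrals is
the inverse square modulus of the scalar just computed, so the density for $W_{\ii t}$ is
$|c(\ii t)|^{-2}$. The factorials are the orders of the symmetry groups. The two families have
the same Levi subgroup, and their leading terms in (ii) are both normalized to unit length, so
the remaining constant is the same.
\end{proof}

The rectangular shape of $\tau$ enters through the following observation. We write
$(\cdot)^\flat$ for the orthogonal projection onto the $K$-type $\tau^\flat$.

\begin{lemma}\label{lem:fraction}
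There is $\varpi>0$ such that $|(v\otimes f)^\flat|^2=\varpi|v|^2|f|^2$ for every real vector
$v\in\R^k$ and every $f$ in the space of $\tau$.
\end{lemma}

\begin{proof}
The representation $\C^k\otimes\tau$ has exactly two constituents. One is $\tau^\flat$, and the
other has highest weights $(w+2,w+1,\dots,\pm(w+1))$. Put $K_{jl}=E_{jl}-E_{lj}$. The operator
$-\sum_{j<l}K_{jl}\otimes\tau(K_{jl})$ is half a difference of Casimir operators. It acts on the
two constituents by $-(w+n)$ and $w+1$, respectively. Its expectation in $v\otimes f$ is zero,
because $\langle K_{jl}v,v\rangle=0$ for real $v$. Thus $\varpi=(w+1)/(2w+n+1)$.
\end{proof}

Let $v(g)\in\R^k$ be the last row of $g$. It is left $N$-invariant and has length $e^{x_k}$.
Denote by $\lambda_{\hat\jmath}$ the sequence $\lambda$ with its $j$th entry removed.

\begin{theorem}[Difference equation]\label{thm:difference}
There is a constant $b$ with $|b|^2=4\pi\varpi/(w-1)$ such that
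\begin{equation}\label{eq:difference}
 (v\otimes W_\lambda)^\flat
 =b\sum_{j=1}^n\Bigl(\prod_{l\ne j}\frac{2\pi}{\lambda_j-\lambda_l}\Bigr)
 W^\flat_{(\lambda_j+1/2,\ \lambda_{\hat\jmath})}.
\end{equation}
\end{theorem}

\begin{proof}
The coordinates of $v\otimes W_\lambda$ are Whittaker functions of $I(\lambda)\otimes\C^k$.
This representation is filtered according to the $n$ blocks, and
$D_w\otimes\C^2=D_{w+1}[\frac12]\oplus D_{w-1}[\frac12]$. Its $2n$ subquotients are thus
obtained by replacing one factor $D_w[\lambda_j]$ with $D_{w\pm1}[\lambda_j+\frac12]$. For
generic $\lambda$ they are irreducible and have distinct infinitesimal characters, so their sum
is direct. Those containing $D_{w+1}$ do not contain $\tau^\flat$, since the weights of
$\tau^\flat$ have no coordinate larger than $w+1$. Uniqueness of Whittaker functionals now gives
\[
 (v\otimes W_\lambda)^\flat=\sum_jB_j(\lambda)W^\flat_{(\lambda_j+1/2,\ \lambda_{\hat\jmath})}.
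\]
Each summand is cut out by an element of the centre of the enveloping algebra with coefficients
rational in $\lambda$. Hence the $B_j$ are meromorphic. By symmetry it suffices to compute
$B_1$.

Take $\lambda$ generic and far in the positive chamber, and evaluate at $z_Ta_\xi$. The last row
of this matrix is $e^{nT}\xi_n^{-1/2}e_k$. The $j$th summand is a multiple of the Jacquet integral
for the decreasing arrangement of its exponents. As in Proposition~\ref{prop:standard}(ii), it
is therefore $O(e^{(n+1-j)T}|E(\lambda,T)|)$. After division by $e^{nT}E(\lambda,T)$, only $j=1$
contributes to the limit. By \eqref{eq:lower},
\[
 c(\lambda)\Bigl(\frac{4\pi}{w-1}\Bigr)^{1/2}(e_k\otimes e)^\flat
 =B_1(\lambda)\,c^\flat(\lambda_1+\tfrac12,\lambda_{\hat1})\,e^\flat .
\]
We have $L(s)/L^\flat(s+\frac12)=2\pi/s$, and Lemma~\ref{lem:fraction} gives
$|(e_k\otimes e)^\flat|^2=\varpi$. This proves the formula.
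\end{proof}

Let $F$ be a nonzero entire function on $\C^n$ which is symmetric and even, and which is
$O(e^{-|\im\lambda|^2})$ in vertical strips. Its wave packet is
\begin{equation}\label{eq:packet}
 h=\int_{\R^n}F(\ii t)W_{\ii t}\,\mu(\ii t)\dd t .
\end{equation}

\begin{corollary}[An exact second moment]\label{cor:moment}
The measure $|h|^2\Delta_B^{-1}\dd x$ is invariant under $x_j\mapsto-x_{k+1-j}$, and
\begin{equation}\label{eq:moment}
 \frac{\|e^{x_k}h\|^2}{\|h\|^2}=\frac{4\pi n}{w-1}\cdot
 \frac{\int|F(\ii t_1-\frac12,\ii t_2,\dots,\ii t_n)|^2\,\widetilde\mu(t)\dd t}
      {\int|F(\ii t)|^2\mu(\ii t)\dd t},
\end{equation}
where
\[
 \widetilde\mu(t)=\prod_{l>1}|L(\tfrac12+\ii t_1-\ii t_l)|^{-2}
 \prod_{1<j<l}|L(\ii t_j-\ii t_l)|^{-2}.
\]
\end{corollary}

\begin{proof}
Let $J$ be the antidiagonal matrix with alternating entries $\pm1$. The involution
$g^\iota=J\,{}^{\mathsf t}g^{-1}J^{-1}$ preserves $N$, $\psi$ and $K$, and it sends $x_j$ to
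$-x_{k+1-j}$. By uniqueness, $\tau(J)^{-1}W_\lambda(g^\iota)$ is a multiple of
$W_{\lambda^*}(g)$, where $\lambda^*=(-\lambda_n,\dots,-\lambda_1)$. Since
$c(\lambda^*)=c(\lambda)$, Proposition~\ref{prop:standard}(ii) shows that the multiple is a
constant of modulus one. As $F$ is even and symmetric, the first assertion follows.

Insert \eqref{eq:difference} into \eqref{eq:packet}. With $s=\lambda_1-\lambda_l$, the factor of
$B_1\mu$ belonging to the pair $(1,l)$ is
\[
 \frac{2\pi}{s\,L(s)L(-s)}=\frac1{L^\flat(s+\frac12)L(-s)},
\]
which is entire. The $n$ terms therefore converge separately, and by symmetry they are equal. In
the first term, move $\lambda_1$ to the line $\re\lambda_1=-\frac12$. This is justified by
Proposition~\ref{prop:standard}(i) and the decay of $F$. We obtain
\[
 (v\otimes h)^\flat=\int A(t)W^\flat_{\ii t}\,\mu^\flat(\ii t)\dd t,\qquad
 A(t)=nb\,F(\ii t_1-\tfrac12,\ii t_2,\dots,\ii t_n)
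 \prod_{l>1}\frac{L^\flat(\ii t_l-\ii t_1)}{L(\frac12+\ii t_l-\ii t_1)}.
\]
Here $|A|^2\mu^\flat=n^2|b|^2|F(\ii t_1-\frac12,\dots)|^2\widetilde\mu$. By
Lemma~\ref{lem:fraction}, $\|(v\otimes h)^\flat\|^2=\varpi\|e^{x_k}h\|^2$. Both formulas of
Proposition~\ref{prop:standard}(iii) now give \eqref{eq:moment}.
\end{proof}

\section{Wave packets in the cusp}\label{sec:packets}

For $0<\eta\leq\frac12$, take
\[
 F(\lambda)=\prod_{j=1}^nf(\lambda_j)^n,\qquad
 f(z)=e^{z^2}\Bigl(\frac{\sinh(z/\eta)}{z/\eta}\Bigr)^2,
\]
and let $h$ be the packet \eqref{eq:packet}, rescaled so that $\|h\|=1$. It defines two
probability measures. The first is the spectral measure $\mathbf Q$ on $t\in\R^n$, proportional
to $|F(\ii t)|^2\mu(\ii t)\dd t$. The second is $\mathbf P=|h|^2\Delta_B^{-1}\dd x$ on
$x\in\R^k$.

\begin{lemma}\label{lem:ensemble}
There are absolute constants $A_0\geq1$ and $C_0$ such that
\[
 \mathbf Q(|t_1|>A_0\eta)\leq e^{-n},\qquad
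 \int t_1^2\dd\mathbf Q\leq2A_0^2\eta^2,\qquad
 \int e^{2x_k}\dd\mathbf P\leq\Bigl(\frac{e^{C_0/\eta}}w\Bigr)^{n-1}.
\]
\end{lemma}

\begin{proof}
Put
\[
 \theta(t)=t\tanh\pi t,\qquad
 \omega(t)=\cosh(\pi t)\prod_{j\geq0}\Bigl(1+\frac{t^2}{(w+j)^2}\Bigr).
\]
The function $\log\omega$ is even and $2\pi$-Lipschitz. Use the reflection formula, the product
for $|\Gamma(w)/\Gamma(w+\ii t)|^2$, and the bound $\Gamma(w)^2/\Gamma(w+\frac12)^2\leq2/w$.
They give, with a constant $\kappa_w>0$,
\begin{equation}\label{eq:pair}
 |L(\ii t)|^{-2}=\kappa_w\theta(t)\omega(t),\qquad
 |L(\tfrac12+\ii t)|^{-2}\leq\frac{8\pi^2}w\kappa_w\omega(t).
\end{equation}
On $(0,\infty)$ the function $\theta$ increases and $\theta(t)/t^2$ decreases. Writing
$\bar\theta(s)=\theta(|s|+\eta)$, we deduce
\begin{equation}\label{eq:theta}
 \bar\theta(s)\geq\eta^2,\quad
 \theta(t-s)\leq\Bigl(1+\frac{|t|}\eta\Bigr)^2\bar\theta(s),\quad
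 \frac1{2\eta}\int_{-\eta}^\eta\log\theta(t-s)\dd t\geq\log\bar\theta(s)-5.
\end{equation}
For the last bound, use $\theta(t-s)\geq\bar\theta(s)|t-s|^2/(|s|+\eta)^2$ for $|t|\leq\eta$. The
mean of $\log(|t-s|/(|s|+\eta))$ is at least $-1-\log3$, as one sees by treating $|s|\leq2\eta$
and $|s|\geq2\eta$ separately. We also have $|f(\ii t)|\geq\frac14$ for $|t|\leq\eta$, and
\begin{equation}\label{eq:f}
 |f(\ii t)|\leq e^{-t^2}\eta^2/t^2,\qquad |f(\ii t-\tfrac12)|\leq e^{1/4+1/\eta-t^2}.
\end{equation}

Fix $t_2,\dots,t_n$ and put $U=\prod_{l>1}\bar\theta(t_l)\omega(t_l)$. The normalizing integral
of the conditional law of $t_1$ is
\[
 Z=\int_\R|f(\ii t)|^{2n}\prod_{l>1}\theta(t-t_l)\omega(t-t_l)\dd t\geq\eta\,e^{-O(n)}U,
\]
by Jensen's inequality on $[-\eta,\eta]$. All implied constants in this proof are absolute. For
$|t|\geq\eta$, the conditional density is therefore at most
\[
 \frac{e^{O(n)}}\eta\Bigl(\frac\eta{|t|}\Bigr)^{4n}\Bigl(\frac{2|t|}\eta\Bigr)^{2n}
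 e^{-2nt^2+2\pi n|t|}\leq\frac{e^{O(n)}}\eta\Bigl(\frac\eta{|t|}\Bigr)^{2n}.
\]
This proves the first two estimates when $A_0$ is large.

In \eqref{eq:moment}, again integrate first in $t_1$, and divide by $\kappa_w^{n-1}$. By
\eqref{eq:pair}--\eqref{eq:f}, the inner integral in the numerator is at most
\[
 e^{2n/\eta+n/2}\Bigl(\frac{8\pi^2}{w\eta^2}\Bigr)^{n-1}U\int_\R e^{-2nt^2+2\pi n|t|}\dd t .
\]
The inner integral in the denominator is $Z$, and the factors in the remaining variables
coincide. The third estimate follows.
\end{proof}

From now on we fix
\begin{equation}\label{eq:parameters}
 \eta=\frac{20C_0}{\log w},\qquad\delta=A_0\eta,\qquad\ell=n\log w .
\end{equation}
We assume that $w$ exceeds a large absolute constant, so that in particular $\delta<2^{-10}$, and
that $n$ is large in terms of $w$. Lemma~\ref{lem:ensemble} then gives
$\int e^{2x_k}\dd\mathbf P\leq e^{-0.9\ell}$. With Corollary~\ref{cor:moment}, this controls $x_k$
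and $x_1$. The intermediate coordinates are controlled by the Casimir operator.

\begin{proposition}\label{prop:casimir}
With $\mathbf P$-probability at least $\frac34$, every product of at most $n$ consecutive $y_j$
is at most $e^{0.76\ell}$.
\end{proposition}

\begin{proof}
Put $Y_j=2\pi y_j$ and $Y=\sum_jY_j(E_{j,j+1}-E_{j+1,j})$. Write $\pm\ii s_1,\dots,\pm\ii s_n$,
with $s_j\geq0$, for the eigenvalues of the skew-symmetric matrix $Y$. Normalize the Casimir
operator $\mathcal C$ so that its eigenvalue is the sum of the squares of the weights. On
$\Delta_B^{-1/2}h(\exp x)$, the operator $-\mathcal C$ acts by
\[
 -\sum_j\partial_{x_j}^2+2\sum_jY_j^2\pm2\ii\tau(Y),
\]
where the sign depends only on conventions. The matrix $Y$ is $K$-conjugate to a block diagonal
rotation generator with speeds $s_j$. Hence $\|\tau(Y)\|\leq(w+1)\sum s_j$. Also
$\sum Y_j^2=\sum s_j^2$. With $\sigma=(w+1)/2$, the potential is therefore bounded below by
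$2\sum(s_j-\sigma)^2-2n\sigma^2$.

The eigenvalue of $-\mathcal C$ on $I(\ii t)$ is $-nw^2/2+2\sum t_j^2$, so $h$ and $\mathcal Ch$
are square integrable. As the potential is bounded below, the usual cutoff argument allows us to
integrate by parts and discard the kinetic term. By Lemma~\ref{lem:ensemble},
\[
 \int\sum_j(s_j-\sigma)^2\dd\mathbf P
 \leq n\sigma^2-\frac{nw^2}4+\int\sum_jt_j^2\dd\mathbf Q\leq nw .
\]
Thus $\sum(s_j-\sigma)^2\leq4nw$ with probability at least $\frac34$. Assume this inequality.

The entry of $Y^2+\sigma^2$ in position $(j,j+2)$ is $Y_jY_{j+1}$. The sum of the entries on one
diagonal is at most the trace norm. Therefore
\[
 \sum_jY_jY_{j+1}\leq2\sum_j|s_j^2-\sigma^2|
 \leq2\sum_j\bigl((s_j-\sigma)^2+2\sigma|s_j-\sigma|\bigr)\leq16nw^{3/2}.
\]
Moreover, each $Y_j$ is at most $\max_ls_l\leq3nw$. A product of at most $n$ consecutive $y_j$
consists of $q\leq n/2$ adjacent pairs and at most one further factor. By the inequality of
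arithmetic and geometric means, it is at most
\[
 3nw\,(16nw^{3/2}/q)^q\leq3nw\,e^n(16w^{3/2})^{n/2}\leq w^{0.76n}.\qedhere
\]
\end{proof}

Let $\Omega$ be the set of $g\in G$ such that
\begin{equation}\label{eq:Omega}
 x_k<-0.4\ell,\qquad \min_{j\leq n}x_j>-0.36\ell,\qquad
 \max_{j>n}x_j<0.36\ell,\qquad x_1>0.4\ell .
\end{equation}
Let $\mathcal E$ be the spectral projection of $L^2(N\backslash G,\psi)$ onto the representations
$I(\ii t)$ with $\max_j|t_j|\leq\delta$.

\begin{theorem}[Localization in the cusp]\label{thm:cusp}
There is a nonzero $\tau$-isotypic function $h_0\in C_c^\infty(N\backslash G,\psi)$, supported in
$\Omega$, such that $\|\mathcal Eh_0\|\geq\frac13\|h_0\|$.
\end{theorem}

\begin{proof}
By Markov's inequality and symmetry, the first and last conditions in \eqref{eq:Omega} each fail
with probability at most $e^{-0.1\ell}$. If both hold, the conclusion of
Proposition~\ref{prop:casimir} implies the other two. Thus $\mathbf P(\Omega)\geq\frac12$.
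Lemma~\ref{lem:ensemble} gives $\|h-\mathcal Eh\|^2\leq ne^{-n}$, and so
\[
 \|\mathcal E(1_\Omega h)\|\geq|\langle1_\Omega h,\mathcal Eh\rangle|
 \geq\tfrac12-(ne^{-n})^{1/2}>\tfrac25\geq\tfrac25\|1_\Omega h\| .
\]
Some coordinate of $1_\Omega h$ satisfies the same strict inequality. The set $\Omega$ is open and
right $K$-invariant, so that coordinate is $\tau$-isotypic and can be approximated by functions of
the required kind.
\end{proof}

\section{Poincar\'e series and the automorphic spectrum}\label{sec:poincare}

Extend $\psi$ to the standard character of $N(\Q)\backslash N(\A)$, and give that quotient volume
one. For $g\in\GL_k(\A)$, let $X_j(g)$ be the logarithm of the id\`ele norm of the $j$th diagonal
entry in an Iwasawa decomposition. For $H\in C_c^\infty(N(\A)\backslash\GL_k(\A),\psi)$, set
\[
 P_H(g)=\sum_{\gamma\in N(\Q)\backslash\GL_k(\Q)}H(\gamma g).
\]
This function has compact support in $\GL_k(\Q)\backslash\GL_k(\A)$. We do not divide by the centre.

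\begin{lemma}[Absence of Kloosterman terms]\label{lem:isometry}
Suppose that $H(-g)=H(g)$ and that $|\det g|_p$ is constant on the support of $H$ for every prime
$p$. Suppose also that, for some real number $B$, the support satisfies
\begin{equation}\label{eq:separation}
 X_k<-B<\min_{j\leq n}X_j,\qquad \max_{j>n}X_j<B<X_1 .
\end{equation}
Then $\|P_H\|^2=2\|H\|^2$.
\end{lemma}

\begin{proof}
Unfolding and the Bruhat decomposition give
\[
 \|P_H\|^2=\sum_\gamma\int_{N_\gamma(\Q)\backslash\GL_k(\A)}H(\gamma g)\overline{H(g)}\dd g,
 \qquad N_\gamma=N\cap\gamma^{-1}N\gamma,
\]
where $\gamma$ runs over the rational monomial matrices. A term vanishes unless
$\psi(\gamma u\gamma^{-1})=\psi(u)$ on $N_\gamma(\A)$. Testing this on the simple root groups shows
that $\gamma$ must be block antidiagonal with scalar blocks. Let their sizes be
$k_1,\dots,k_r$, from the top right to the bottom left. If $r=1$, the determinant condition forces
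$\gamma=\pm1$. These two terms contribute $2\|H\|^2$.

Suppose $r\geq2$, so that $k_r\leq n$ or $k_1\leq n$. Write $\|\cdot\|_\A$ for the product of the
local norms of a vector. It is invariant under rational scalars. The last row of $\gamma$ is a
rational multiple of $e_{k_r}$, so
\[
 X_k(\gamma g)=\log\|e_{k_r}g\|_\A\geq X_{k_r}(g).
\]
The first column of $\gamma^{-1}$ is a rational multiple of $e_j$ with $j=k-k_1+1$, so
\[
 X_1(\gamma g)=-\log\|g^{-1}e_j\|_\A\leq X_j(g).
\]
If $g$ and $\gamma g$ both lie in the support, the first inequality contradicts
\eqref{eq:separation} when $k_r\leq n$. The second contradicts it when $k_1\leq n$. The integrand is
therefore zero.
\end{proof}

We use Arthur's multiplier theorem \cite[Theorem III.4.2]{Arthur83} in the following form. Let
$\alpha(z_1,\dots,z_k)$ be the Laplace transform of a symmetric distribution on $\R^k$ supported in
the Euclidean ball of radius $R$. Let $\phi\in C_c^\infty(G)$ be $K$-finite on both sides and
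supported in $K\exp\{|x|\leq1\}K$. Then there is $\phi_\alpha\in C_c^\infty(G)$, supported in
$K\exp\{|x|\leq R+1\}K$, such that
\[
 \pi(\phi_\alpha)=\alpha(z_\pi)\,\pi(\phi)
\]
for every irreducible admissible $\pi$ with weights $z_\pi$. By Kostant's convexity theorem
\cite{Kostant}, right convolution with $\phi_\alpha$ moves each coordinate $x_j$ of a support by at
most $R+1$.

The representation $L^2(N\backslash G,\psi)$ is tempered. A tempered representation containing
$\tau$ is induced from unitary characters and unitary twists of $D_a$ with $a\leq w$, by Frobenius
reciprocity. Its weights therefore lie in
\[
 \mathcal Z=\{z\in\C:\ \re z\in\tfrac12\Z,\ |\re z|\leq w/2\}.
\]
The next lemma is proved in Appendix~\ref{app:multiplier}.

\begin{lemma}\label{lem:multiplier}
Let $k$ be large and $q=\lceil2\log_2k\rceil$. There is an entire function $\chi$, the Laplace
transform of a distribution supported in $|x|\leq24(q+1)/\delta$, such that
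\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\chi(z)|\leq1+k^{-2}$ for $z\in\mathcal Z$;
\item $|\chi(\pm w/2+\ii t)|\geq1-k^{-2}$ for $|t|\leq\delta$;
\item $|\chi(z)|\,|z^2-w^2/4|^q\leq(32w\delta)^q$ for $z\in\mathcal Z$.
\end{enumerate}
\end{lemma}

For a representation $\Pi$ unramified at $p$, let $a_\Pi(p^j)$ be the sum of the $j$th powers of its
Satake parameters.

\begin{theorem}[A point of the automorphic spectrum]\label{thm:point}
For every sufficiently large even $n$ there is an isobaric sum $\Pi$ of unitary level one cuspidal
representations, of total dimension $k=2n$, with the following properties. Every weight of $\Pi$ is
within $128\delta$ of $\pm w/2$, and
\begin{equation}\label{eq:small-hecke}
 |a_\Pi(p^j)|\leq k^{1/2}\qquad(p^j\leq\log k).
\end{equation}
\end{theorem}

\begin{proof}
Let $h_0$ be as in Theorem~\ref{thm:cusp}, and write $\mathsf R$ for right convolution. Cutting an
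approximate identity on both sides by the idempotent of $\tau$, we find $\phi$ as above such that
$h_1=\mathsf R(\phi)h_0$ is nonzero and $\tau$-isotypic, with
$\|\mathcal Eh_1\|\geq\frac14\|h_1\|$. Put
\[
 \zeta_j=\Bigl(\frac{z_j^2-w^2/4}{64w\delta}\Bigr)^q,\qquad
 \alpha_l(z)=\mathsf e_l(\zeta_1,\dots,\zeta_k)\prod_{j=1}^k\chi(z_j)\qquad(0\leq l\leq k),
\]
where $\mathsf e_l$ is the $l$th elementary symmetric polynomial. Multiplication by a polynomial
does not enlarge the support of the underlying distribution. Each $\alpha_l$ is therefore a
multiplier of radius $R=O(\delta^{-1}\sqrt k\log k)=o(\ell)$.

Set $g_l=\mathsf R(\phi_{\alpha_l})h_0$. By Lemma~\ref{lem:multiplier}, $|\alpha_0|\geq\frac12$ on
the spectrum of $\mathcal E$. On $\mathcal Z^k$ the same lemma gives
\[
 |\alpha_l|\leq(1+k^{-2})^k\binom kl2^{-ql}\leq2k^{-l}.
\]
It follows that
\begin{equation}\label{eq:local-bound}
 \|g_0\|\geq\tfrac18\|h_1\|>0,\qquad \|g_l\|\leq16k^{-l}\|g_0\| .
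\end{equation}

At each prime $p$, take the right $\GL_k(\Z_p)$-invariant, $\psi$-equivariant function which is
supported on $N(\Q_p)\GL_k(\Z_p)$ and equals one at the identity. Let $H_l$ be the product of $g_l$
with these functions. Since $n$ is even, $\tau(-1)=(-1)^{n(w+1)}=1$, so $H_l(-g)=H_l(g)$. The support
of $g_l$ is within $o(\ell)$ of $\Omega$ in each coordinate. Thus Lemma~\ref{lem:isometry} applies to
every $H_l$, with $B=0.38\ell$.

Let $\mathbf M$ be the spectral measure of $P_{H_0}$ in $L^2(\GL_k(\Q)\backslash\GL_k(\A))$,
normalized to have mass one. Forming Poincar\'e series commutes with right convolution. In the
spectral decomposition, $P_{H_l}$ is therefore obtained from $P_{H_0}$ through multiplication by
$\mathsf e_l(\zeta)$. Lemma~\ref{lem:isometry} and \eqref{eq:local-bound} give
\[
 \int|\mathsf e_l(\zeta)|^2\dd\mathbf M\leq(16k^{-l})^2,\qquad
 \int\sum_{l\geq1}|\mathsf e_l(\zeta)|\dd\mathbf M\leq\frac{32}k .
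\]
Outside a set of measure at most $32/k$, the last sum is less than one. The polynomial
$\prod_j(1+X\zeta_j)$ then has no zero in $|X|\leq1$. Hence $|\zeta_j|<1$ for \emph{every} $j$, that
is, $|z_j^2-w^2/4|<64w\delta$. One of the two numbers $|z_j\pm w/2|$ is at least $w/2$, so the other
is less than $128\delta$. No temperedness of the automorphic spectrum has been used.

Next let $T$ be the Hecke operator at $p$ with eigenvalue $a_\Pi(p^j)$, where $p^j\leq\log k$. By
Shintani's formula \cite{Shintani}, the spherical Whittaker transform at $p$ is an isometry onto the
class functions on $\mathrm U(k)$, and it takes our local function to the constant one. Thus
\[
 \|TH_0\|^2=\|H_0\|^2\int_{\mathrm U(k)}|\operatorname{tr}U^j|^2\dd U=j\|H_0\|^2 .
\]
The operator $T$ moves the coordinates $X_1,\dots,X_k$ of the support by at most $j\log p$, and it
multiplies $|\det|_p$ by a constant. Lemma~\ref{lem:isometry} applies to $TH_0$, and gives
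$\int|a_\Pi(p^j)|^2\dd\mathbf M=j$. By Chebyshev's inequality, \eqref{eq:small-hecke} fails on a set
of measure $O((\log k)^2/k)$.

Some point of the spectrum therefore has both properties. By Langlands' spectral decomposition and
the theorem of M\oe glin and Waldspurger \cite{MW}, it is induced from unitary Speh representations
of level one. A Speh representation which is not cuspidal has two weights differing by exactly one.
This is incompatible with the location of the weights, so all the factors are cuspidal.
\end{proof}

\section{Cuspidal constituents and the critical weight}\label{sec:cuspidal}

It remains to show that the representations of Theorem~\ref{thm:point} involve infinitely many cusp
forms. For this we use a form of linear independence of Hecke eigenvalues.

\begin{lemma}\label{lem:independence}
Let $\mathcal R$ be a finite set of level one cuspidal representations with trivial central
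character. For $\rho\in\mathcal R$, let $\nu_\rho$ be a finite measure on $[-1,1]$. If
\begin{equation}\label{eq:relation}
 \sum_{\rho\in\mathcal R}a_\rho(d)\int d^{-\ii u}\dd\nu_\rho(u)=0
\end{equation}
for every prime power $d>1$, then every $\nu_\rho$ is zero.
\end{lemma}

\begin{proof}
Fix $\rho_0\in\mathcal R$. Multiply \eqref{eq:relation} by $\Lambda(d)a_{\rho_0^\vee}(d)d^{-s}$, where
$\Lambda$ is the von Mangoldt function, and sum over $d$. For large $\re s$ we obtain
\[
 \sum_\rho\int\frac{L'}L(s+\ii u,\rho\times\rho_0^\vee)\dd\nu_\rho(u)=0 .
\]
The functions $L(s,\rho\times\rho_0^\vee)$ are holomorphic and nonzero on $\re s\geq1$, except for a
simple pole at $s=1$ when $\rho=\rho_0$ \cite{JS,Shahidi81}. Other poles are excluded because the
central characters are trivial. Consequently
\[
 S(s)=\int\frac{\dd\nu_{\rho_0}(u)}{s+\ii u-1}
\]
agrees on $\re s>1$ with a function holomorphic near $\re s\geq1$. The function $S$ is holomorphic off
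the segment $1+\ii[-1,1]$, and the complement of that segment in a thin open rectangle around it is
connected. Hence $S$ extends to an entire function. It tends to zero at infinity, so $S=0$ and
$\nu_{\rho_0}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi$ be a cuspidal constituent of a representation $\Pi$ from Theorem~\ref{thm:point}. Since
$\pi_\infty$ is unitary and generic, it is induced from characters and representations $D_a[\lambda]$
whose exponents satisfy $|\re\lambda|<\frac12$ \cite{JS}. All its weights are within
$128\delta<\frac18$ of $\pm w/2$. This excludes characters, and it forces $a=w$ and
$|\lambda|\leq128\delta$ in every factor. The central character of $\pi$ is unramified and unitary.
Therefore $\pi=\rho\otimes|\det|^{\ii u}$, where $\rho$ has trivial central character and
$|u|\leq128\delta$. By \eqref{eq:parameters}, $\rho$ satisfies \eqref{eq:main} with $C=5120A_0C_0$.

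Suppose that the set $\mathcal R$ of all $\rho$ obtained in this way, as $n$ varies, is finite. Write
$\Pi=\boxplus_j(\rho_j\otimes|\det|^{\ii u_j})$, and place a mass $1/k$ at each point $(\rho_j,u_j)$ of
$\mathcal R\times[-1,1]$. The total mass lies between $1/\max_{\rho\in\mathcal R}\dim\rho$ and $1$.
Along a subsequence these measures converge to a nonzero measure $(\nu_\rho)$. For each prime power
$d>1$, the left side of \eqref{eq:relation} is the limit of $a_\Pi(d)/k$. It vanishes by
\eqref{eq:small-hecke}, which contradicts Lemma~\ref{lem:independence}.

Thus $\mathcal R$ is infinite. In a fixed dimension, its members have a fixed lowest $K$-type and
bounded Casimir eigenvalue. They are then finite in number, by discreteness of the cuspidal spectrum.
The dimensions are therefore unbounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transition}]
Part (ii) follows from Theorem~\ref{thm:main} when $\varepsilon_0\leq C/\log w_0$.

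For (i), we recall two facts from \cite[Section 1.2 and Sections 4--5]{Chenevier}. If $w\leq23$, one of
Odlyzko's test functions $\Phi$ gives a quadratic form $q_\Phi$ which is positive definite on the real
span of $\mathcal V_w$. For a representation of dimension $m$ and conductor $\mathcal N$, with
parameter \eqref{eq:almost} and all $\lambda_j=0$, the explicit formula gives
\begin{equation}\label{eq:chenevier}
 q_\Phi(V)\leq\widehat\Phi(\ii/4\pi)+\Phi(0)\,m\log\mathcal N,\qquad V=\bigoplus_jV_j .
\end{equation}
The treatment of the zeros, the poles, the primes and the conductor is valid for every unitary cuspidal
representation. Algebraicity is used only to identify the archimedean term with $q_\Phi(V)$.

For general $\lambda_j$, that term is a sum over the pairs $(j,l)$. The pair $(j,l)$ contributes an
integral of the Fourier transform of $\Phi$ against the logarithmic derivative of
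$L(\frac12+\ii t+\lambda_j-\lambda_l,V_j\otimes V_l^\vee)$. This integral is continuous in
$\lambda_j-\lambda_l$ near zero, and there are finitely many possibilities for $(V_j,V_l)$. Hence the
left side of \eqref{eq:chenevier} changes by $o(1)m^2$ as $\varepsilon\to0$, uniformly in $m$. Positive
definiteness gives $q_\Phi(V)\geq c_0m^2$ with $c_0>0$. For small $\varepsilon_0$ we obtain
\[
 \tfrac12c_0m^2\leq\widehat\Phi(\ii/4\pi)+\Phi(0)\,m\log\mathcal N .
\]
This bounds $m$, and discreteness of the cuspidal spectrum completes the proof.
\end{proof}

Under GRH the same argument covers $w=24$. Two problems remain. The constant $w_0$ produced here is
very large, and we do not know the first weight at which stable finiteness fails. The second problem is
Chenevier's question for $\varepsilon=0$. Our construction cannot reach it, because the factor
$e^{C_0/\eta}$ in Lemma~\ref{lem:ensemble} pushes the packet out of the cusp when $\eta\to0$ with $w$
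fixed.

\appendix
\section{Construction of the multiplier}\label{app:multiplier}

We prove Lemma~\ref{lem:multiplier}. Put $M=q+1$ and $a=4/\delta$, and define
\[
 \mathcal K(t)=c_M\Bigl(\frac{\sin at}{at}\Bigr)^{2M},\qquad
 \Theta(t)=\int_{-2\delta}^{2\delta}\mathcal K(t-s)\dd s,
\]
where $c_M$ is chosen so that $\int_\R\mathcal K=1$. Since $(\sin s/s)^{2M}\geq\frac23$ for
$|s|\leq M^{-1/2}$, we have $c_M\leq aM$. The function $\Theta$ is the Fourier transform of a function
supported in $[-2Ma,2Ma]$. For real $t$ and $y$,
\[
 |\mathcal K(t+\ii y)|\leq aM\,e^{2Ma|y|}\min\bigl(1,|at|^{-2M}\bigr).
\]
On the real line it follows that $0\leq\Theta\leq1$, and that $\Theta(t)\geq1-2\cdot4^{1-2M}$ for
$|t|\leq\delta$. If $|t|\geq3\delta$ and $|s|\leq2\delta$, then $|t-s|\geq|t|/3$. Hence
\begin{equation}\label{eq:Theta}
 e^{-2Ma|y|}|\Theta(t+\ii y)|\leq
 \begin{cases}16M,&|t|\leq3\delta,\\ 2(a|t|/3)^{1-2M},&|t|\geq3\delta.\end{cases}
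\end{equation}

Set
\[
 \beta(z)=e^{4Maz}\Theta(-\ii z),\qquad\chi(z)=\beta(z-w/2)+\beta(-z-w/2).
\]
Then $\chi$ is the Laplace transform of a function supported in $|x|\leq6Ma=24(q+1)/\delta$. For
$z\in\mathcal Z$, each of the two arguments of $\beta$ has the form $z'=-y+\ii t$, with $y=0$ or
$y\geq\frac12$. At most one of them has $y=0$, and in that case $|\beta(z')|=\Theta(t)$. If
$y\geq\frac12$, then \eqref{eq:Theta} gives
\[
 |\beta(z')|\leq16Me^{-2May}\leq16Me^{-4M}.
\]
Since $M\geq2\log_2k$, assertions (i) and (ii) follow for large $k$.

For (iii), both arguments $z'$ satisfy
\[
 |z^2-w^2/4|\leq|z'|(w+|z'|)\leq w\delta\,(1+y/\delta)^2(1+|t|/\delta)^2 .
\]
The factor $(1+y/\delta)^{2q}$ is at most $e^{2May}$. The factor $(1+|t|/\delta)^{2q}$ is at most
$16^q$ for $|t|\leq3\delta$, and at most $(a|t|/3)^{2q}$ otherwise. By \eqref{eq:Theta},
\[
 |\chi(z)|\,|z^2-w^2/4|^q\leq32M(16w\delta)^q\leq(32w\delta)^q
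\]
as soon as $q\geq9$. This proves (iii). \qed

\end{document}
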